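\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\cQ{\mathcal{Q}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\eps{\varepsilon}
\def\tV{\widetilde{V}}
\def\tU{\widetilde{U}}
\def\tSigma{\widetilde{\Sigma}}
\def\tGamma{\widetilde{\Gamma}}
\def\Id{\mathrm{Id}}
\def\op{\mathrm{op}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}

\title{Sharp rates in deterministic homogenization\\ for slowly mixing fast dynamics}
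\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the optimal exponent in the rate of convergence of a deterministic fast-slow system to its limiting diffusion. The fast variable follows a Pomeau--Manneville map with parameter $\gamma<1/2$, or a more general nonuniformly expanding map. The slow variable has any dimension, and its smooth coefficients need not commute, be nondegenerate or have product form.

With $N$ steps per unit of slow time, the error in the uniform norm is $O(N^{-1/2+\gamma+\eps})$, and it is $O(N^{-1/2+\eps})$ for rapidly mixing maps. Earlier estimates did not go beyond $N^{-1/4}$, even for a scalar slow variable.

We use the Markov chain representation of Cuny, Dedecker, Korepanov and Merlev\`ede to construct a coupling of Koml\'os--Major--Tusn\'ady type which controls iterated Birkhoff sums as well as Birkhoff sums.
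\end{abstract}

\noindent{\it Keywords:} Homogenization, fast-slow systems, KMT approximation, L\'evy area, nonuniformly expanding maps.

\smallskip
\noindent{\it MSC:} 60F17, 37A50, 60L20.

\section{Introduction and statement of results}

A slow variable which is forced by a fast chaotic one often behaves like the solution of a stochastic differential equation. This is known as deterministic homogenization. A standard test case for the fast dynamics is the intermittent map of Liverani, Saussol and Vaienti \cite{LSV99},
\begin{equation}\label{eq:LSV}
f\colon[0,1]\to[0,1],\qquad
f(y)=\begin{cases} y(1+2^\gamma y^\gamma), & y\le 1/2,\\ 2y-1, & y>1/2.\end{cases}
\end{equation}
We take $\gamma\in(0,1/2)$, put $\beta=1/\gamma$, and let $\mu$ be the absolutely continuous invariant probability measure. The neutral fixed point at $0$ slows down mixing: the first return time $\tau$ to $(1/2,1]$ satisfies \cite{Y99}
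\begin{equation}\label{eq:tails}
C^{-1}j^{-\beta}\le \Leb(\tau\ge j)\le Cj^{-\beta}.
\end{equation}

Fix $x_0\in\bR^d$, draw $y_0$ from $\mu$, and consider the recursion
\begin{equation}\label{eq:fs}
x_{k+1}=x_k+N^{-1}a(x_k,y_k)+N^{-1/2}b(x_k,y_k),\qquad y_{k+1}=f(y_k).
\end{equation}
We assume that the $\bR^d$-valued functions $a,b$ are $C^\infty$ in $x$ and that, for some $\alpha\in(0,1]$ and every multi-index $j$,
\begin{equation}\label{eq:hyp}
\sup_x\bigl(\|\partial_x^ja(x,\cdot)\|_{C^\alpha}+\|\partial_x^jb(x,\cdot)\|_{C^\alpha}\bigr)<\infty,
\qquad \int b(x,\cdot)\,d\mu=0\ \text{ for all }x.
\end{equation}
Let $X_N\in C([0,1],\bR^d)$ be the piecewise linear path with $X_N(k/N)=x_k$. By work of Gottwald and Melbourne \cite{GM13}, Kelly and Melbourne \cite{KM16,KM17}, and finally \cite{CFKMZ,KKM22} in the full range $\gamma<1/2$, the process $X_N$ converges in law to the solution of
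\begin{equation}\label{eq:SDE}
dX=\tilde a(X)\,dt+\cQ(X)^{1/2}\,dB,\qquad X(0)=x_0 .
\end{equation}
Here, writing $b_k=b(x,y_k)$ and $\bar a(x)=\int a(x,\cdot)\,d\mu$,
\begin{equation}\label{eq:coef}
\tilde a(x)=\bar a(x)+\sum_{k\ge1}\bE[(D_xb_k)\,b_0],\qquad
\cQ(x)=\bE[b_0\otimes b_0]+\sum_{k\ge1}\bE[b_0\otimes b_k+b_k\otimes b_0].
\end{equation}
The series converge together with all their derivatives, uniformly in $x$, by \eqref{eq:corr} below. In particular $\cQ^{1/2}$ is Lipschitz \cite[Thm.~5.2.3]{SV79}.

Our subject is the speed of this convergence.

\begin{defn}
With infima taken over all couplings of $X_N$ and $X$, let
\[
\cW(X_N,X)=\inf\bE\min\{1,\|X_N-X\|_\infty\},\qquad
\Pi(X_N,X)=\inf\{r:\bP(\|X_N-X\|_\infty>r)\le r\}.
\]
These are the \emph{Wasserstein distance} for the truncated uniform metric and the \emph{Prokhorov distance}.
\end{defn}

The first rates are due to Antoniou and Melbourne \cite{AM19}. They treat $d=1$ and $b(x,y)=h(x)v(y)$, and their bounds are at best
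\[
\Pi(X_N,X)=O\bigl(N^{-(1-2\gamma)/4+\eps}\bigr).
\]
Liu and Wang \cite{LW24} gave Wasserstein analogues. Rates for vector-valued Birkhoff sums, which is the case $a=0$ and $b=b(y)$, were obtained by Paviato \cite{Pa} and Fleming-V\'azquez \cite{FV}; see \cite{FVW} for sequential systems. For multiplicative noise in higher dimension and well mixing fast dynamics, Kifer \cite{Ki22} and Friz and Kifer \cite{FK24} proved strong approximations with error $O(N^{-c})$ for some small $c>0$.

We know of no bound for \eqref{eq:fs} with noncommuting vector fields that reaches $N^{-1/4}$, even when $f$ is the doubling map. For scalar Birkhoff sums, Cuny, Dedecker, Korepanov and Merlev\`ede \cite{CDKM} passed the corresponding threshold and obtained the optimal error $n^{\gamma}$, up to logarithms, in the almost sure invariance principle. However, such a result does not yield a rate for \eqref{eq:fs}. When the vector fields $b(\cdot,y)$ do not commute, the slow variable is not a continuous function of the Birkhoff sums: it also depends on the iterated sums, whose limits involve L\'evy areas. We prove:

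\begin{thm}\label{thm:main}
Let $f$ be the map \eqref{eq:LSV} with $\gamma\in(0,1/2)$, and assume \eqref{eq:hyp}. For every $\eps>0$,
\[
\cW(X_N,X)=O\bigl(N^{-\frac12+\gamma+\eps}\bigr),\qquad
\Pi(X_N,X)=O\bigl(N^{-\frac{1-2\gamma}{2+2\gamma}+\eps}\bigr).
\]
\end{thm}

Neither exponent can be improved:

\begin{prop}\label{prop:opt}
For each $\gamma\in(0,1/2)$ there are $a,b$ satisfying \eqref{eq:hyp} and $c>0$ such that, for all large $N$,
\[
\cW(X_N,X)\ge cN^{-\frac12+\gamma},\qquad \Pi(X_N,X)\ge cN^{-\frac{1-2\gamma}{2+2\gamma}} .
\]
\end{prop}

\begin{rmk}
The theorem extends to mixing nonuniformly expanding maps (Theorem~\ref{thm:NUE}). If the return times have all moments, as for the doubling and Gauss maps, both distances are $O(N^{-1/2+\eps})$.
\end{rmk}

\begin{rmk}
We do not remove the factor $N^\eps$. Our coupling is built for each $N$ separately, so, unlike \cite{FK24}, we make no almost sure statement.
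\end{rmk}

\begin{rmk}
We take from \cite{CDKM} its main idea: write the dynamics as a function of a Markov chain driven by independent innovations, cut off the memory, and condition on separating blocks as in Berkes, Liu and Wu \cite{BLW14}. At that point these papers quote a strong approximation theorem for independent variables, which gives no information on areas. We replace it by a direct construction. Its ingredients are the dyadic expansion of Koml\'os, Major and Tusn\'ady \cite{KMT75} and the martingale embedding used by Eldan, Mikulincer and Zhai \cite{EMZ} for a single sum. Dyadic couplings involving L\'evy areas were introduced by Davie \cite{Da14} for numerical schemes with Gaussian increments.
\end{rmk}

In Section~\ref{sec:red} we reduce \eqref{eq:fs} to a recursion driven by finitely dependent noise. Section~\ref{sec:coupling} couples this noise and its iterated sums with a Brownian motion. Section~\ref{sec:proof} transfers the coupling to the slow variable and proves Theorem~\ref{thm:main}. General maps and optimality are treated in Section~\ref{sec:NUE}.

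Throughout, $N$ is large and $|\cdot|$ is the Euclidean norm of a vector or tensor. For a random variable $Y$ and a number $c>0$, both depending on $N$ and possibly on further parameters, we write $Y\prec c$ or $Y=O_\prec(c)$ if
\[
\|Y\|_{L^p}\le C_{p,\eps}N^\eps c\qquad\text{for all }p\ge1,\ \eps>0,
\]
uniformly in the parameters. Such bounds can be added, multiplied, integrated over a parameter, and maximized over polynomially many parameters. They imply that $|Y|\le N^\eps c$ outside an event of probability $O(N^{-p})$, for any $\eps$ and $p$. Probability spaces are enlarged whenever necessary.

\section{Reduction to finitely dependent noise}\label{sec:red}

\subsection{Outline}

We make two approximations. First, $a$ and $b$ are replaced by combinations of $N^{o(1)}$ fixed vector fields, whose coefficients are observables of the fast variable. Then each observable is replaced by a function of finitely many independent innovations. Proposition~\ref{prop:approx} is the only property of $f$ that we use.

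\subsection{The Markov chain}\label{sec:MC}

The following is proved in \cite[Sections 2 and 3]{CDKM}, building on \cite{Ko18}. There are iid random words $\eta_k$ in a countable alphabet, each with an integer height, and a stationary Markov chain $g_{k+1}=U(g_k,\eta_{k+1})$. Its states are pairs (word, level). The chain climbs one level at each step, and from the top of a word it moves to $(\eta_{k+1},0)$. There is also a map $\pi$ such that $y_k=\pi(g_k,g_{k+1},\dots)$ has the following properties.
\begin{enumerate}
\item[(M1)] The law of $y_0$ is $\mu$, and $y_{k+1}=f(y_k)$ \cite[Lem.~2.4]{CDKM}.
\item[(M2)] Start two copies of the chain from independent stationary states and give them the same innovations. The time $T$ at which they merge satisfies $\bP(T\ge j)\le Cj^{1-\beta}\log^2j$ for $j\ge2$ \cite[Lem.~3.1]{CDKM}.
\item[(M3)] For H\"older $v$, let $\Delta_j$ be the largest change in $v(y_0)$ that can be caused by altering the trajectory after time $j$. Then $\bE\Delta_j\le C_r\|v\|_{C^\alpha}(j^{-r/2}+\bP(T\ge[j/r]))$ for each $r\ge1$ \cite[Prop.~3.2 and its proof]{CDKM}.
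\end{enumerate}
We extend $(g_k,\eta_k)$ to a stationary sequence indexed by $\bZ$.

\begin{prop}\label{prop:approx}
For every real $v\in C^\alpha$ and $m\ge2$,
\[
\bE\bigl|v(y_0)-\bE[v(y_0)\mid\eta_{-m},\dots,\eta_m]\bigr|\le C\|v\|_{C^\alpha}\,m^{1-\beta}\log^2m .
\]
\end{prop}

\begin{proof}
The point $y_0$ is a function of three independent arguments: $g_{-m-1}$, $(\eta_{-m},\dots,\eta_m)$ and $(\eta_k)_{k>m}$. Replace the first and third by independent copies, and call the result $y_0^*$. By Jensen's inequality the left side is at most $\bE|v(y_0)-v(y_0^*)|$. Outside an event of probability at most $\bP(T>m)$, the two trajectories agree from time $0$ to time $m$. So the left side is at most $2\|v\|_{C^\alpha}\bP(T>m)+\bE\Delta_m$. Apply (M2), and (M3) with $r=2\beta$.
\end{proof}

Taking $m=[(k-1)/2]$, we see that centered observables satisfy
\begin{equation}\label{eq:corr}
|\bE[v(y_0)v'(y_k)]|\le C\|v\|_{C^\alpha}\|v'\|_{C^\alpha}(1+k)^{1-\beta}\log^2(2+k),\qquad k\ge0.
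\end{equation}
This is summable because $\beta>2$.

\subsection{Finitely many vector fields}

Let $R=\log N$ and $\chi_R=\chi(\cdot/R)$, where $\chi$ is smooth, equals $1$ on $[-1,1]^d$, and is supported in $(-2,2)^d$. Expand $\chi_{2R}b$ and $\chi_{2R}(a-\bar a)$ in real Fourier series in $x$ on $[-4R,4R]^d$, and multiply by $\chi_R$. By \eqref{eq:hyp} and integration by parts, the coefficients of frequency $k\in\bZ^d$ are centered observables with $C^\alpha$ norm at most $C_j(1+|k|/R)^{-j}$, for every $j$. Hence, for each $\eps>0$, the frequencies $|k|>RN^\eps$ contribute $O(N^{-p})$ for all $p$, together with their first ten derivatives in $x$.

Keeping as few frequencies as possible, we obtain an integer $M\prec1$, vector fields $h_1,\dots,h_M$ supported in $[-2R,2R]^d$, and centered observables $v,w\colon[0,1]\to\bR^M$ with the following properties. We have $\|h_r\|_{C^{10}}\le1$ and $\|v_r\|_{C^\alpha},\|w_r\|_{C^\alpha}\le C$. With $h=(h_1,\dots,h_M)$ viewed as a $d\times M$ matrix and $a_0=\chi_R\bar a$,
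\begin{equation}\label{eq:fourier}
\chi_Rb=h(x)v(y)+O(N^{-10}),\qquad \chi_Ra=a_0(x)+h(x)w(y)+O(N^{-10}),
\end{equation}
where the errors and their first ten $x$-derivatives are measured in $C^\alpha$, uniformly in $x$. Since $M\prec1$, powers of $M$ are absorbed by the symbol $\prec$.

Put $V_k=v(y_k)$, $U_k=w(y_k)$ and
\[
\Sigma=\sum_{k\in\bZ}\bE[V_0\otimes V_k],\qquad \Gamma=\sum_{k\ge1}\bE[V_0\otimes V_k].
\]
For an $M\times M$ matrix $A$, write $h^{(2)}(x)A=\sum_{r,r'}A^{rr'}Dh_{r'}(x)h_r(x)$. Given a Brownian motion $W$ with covariance $\Sigma$, let $\phi_{s,t}$ be the flow of the It\^o equation
\begin{equation}\label{eq:flow}
d\phi=a_N(\phi)\,dt+h(\phi)\,dW,\qquad a_N=a_0+h^{(2)}\Gamma .
\end{equation}
The drift $a_N$ and the diffusion matrix $\cQ_N=h\Sigma h^T$ are given by \eqref{eq:coef} with $a_0$ and $hv$ in place of $\bar a$ and $b$. Likewise, $|\partial^jh(x)\,\Sigma^{1/2}|^2$ is the trace of the asymptotic covariance of the observable $\partial^jh(x)\,v$. So \eqref{eq:corr} and \eqref{eq:fourier} show that
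\begin{equation}\label{eq:unif}
\|a_N\|_{C^9}+\|h\Sigma^{1/2}\|_{C^9}\le C\quad\text{uniformly in }N .
\end{equation}

\begin{lemma}\label{lem:limit}
The process $\phi(t)=\phi_{0,t}(x_0)$ can be coupled with $X$ so that, with probability $1-O(N^{-1})$, we have $\|\phi\|_\infty\le R/2$ and $\|\phi-X\|_\infty\le N^{-1}$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:unif} and the exponential martingale inequality. There is a standard Brownian motion $B$ with $d\phi=a_N(\phi)\,dt+\cQ_N(\phi)^{1/2}dB$. Use it in \eqref{eq:SDE}. On $[-R,R]^d$ we have $|a_N-\tilde a|+|\cQ_N-\cQ|\le CN^{-10}$. The inequality
\begin{equation}\label{eq:sqrt}
\|A^{1/2}-A'^{1/2}\|_{\op}\le\|A-A'\|_{\op}^{1/2}
\end{equation}
for positive semidefinite matrices gives $|\cQ_N^{1/2}-\cQ^{1/2}|\le CN^{-5}$ there. As $\tilde a$ and $\cQ^{1/2}$ are Lipschitz, Gronwall's lemma bounds the $L^2$ norm of $\sup|\phi-X|$, up to the exit of $\phi$ from the cube, by $CN^{-5}$.
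\end{proof}

\subsection{Cutting off the memory}

Let $\kappa$ be either $1/\beta$ or $3/(2\beta+2)$. In both cases $1/\beta\le\kappa<1/2$. Set
\[
m=\lceil N^\kappa\rceil,\qquad \delta=m/\sqrt N .
\]
Let $L$ be the power of two in $[4m^2,8m^2)$, and let $n$ be the least power of two with $nL\ge N$. Define
\[
\tV_k=\bE[V_k\mid\eta_{k-m},\dots,\eta_{k+m}],
\]
define $\tU_k$ in the same way, and put $\xi_k=N^{-1/2}\tV_k+N^{-1}\tU_k$.

Let $\bar x_k$ solve \eqref{eq:fs} with $\chi_Ra,\chi_Rb$ in place of $a,b$. It equals $x_k$ until it leaves $[-R,R]^d$. By \eqref{eq:fourier} and Proposition~\ref{prop:approx},
\begin{equation}\label{eq:rec}
\bar x_{k+1}=\bar x_k+N^{-1}a_0(\bar x_k)+h(\bar x_k)\xi_k+\rho_k,
\end{equation}
where the total error $\cV=\sum_{0\le k<nL}|\rho_k|$ satisfies
\begin{equation}\label{eq:V}
\bE\cV\prec N^{1/2}m^{1-\beta}.
\end{equation}

Let $\tSigma,\tGamma$ be defined as $\Sigma,\Gamma$, with $\tV$ in place of $V$. Use Proposition~\ref{prop:approx} for $k\le2m$, and \eqref{eq:corr} with independence for $k>2m$. This gives
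\[
\sum_{k\ge0}\bigl|\bE[\tV_0\otimes\tV_k]-\bE[V_0\otimes V_k]\bigr|\prec m^{2-\beta}\le\delta^2,
\]
because $m^\beta\ge N$. Therefore
\begin{equation}\label{eq:cov}
|\tSigma-\Sigma|+|\tGamma-\Gamma|\prec\delta^2,\qquad \bE|\tV_1+\dots+\tV_j|^2\prec j .
\end{equation}

For a sequence $(z_k)$ of vectors and an interval $I$ of integers, write
\[
z_I=\sum_{k\in I}z_k,\qquad z^{(2)}_I=\sum_{k<k',\ k,k'\in I}z_k\otimes z_{k'} .
\]
A \emph{dyadic interval} has the form $[i2^j,(i+1)2^j)\cap\bZ$ with $j\ge0$. Its left and right halves are $I_-$ and $I_+$. We have Chen's relation and its iterate:
\begin{equation}\label{eq:chen}
z^{(2)}_I=z^{(2)}_{I_-}+z^{(2)}_{I_+}+z_{I_-}\otimes z_{I_+},\qquad
z^{(2)}_I=\sum_{J\subseteq I,\ |J|\ge2}z_{J_-}\otimes z_{J_+}.
\end{equation}
Sums over subintervals always run over dyadic ones.

We shall use Rosenthal's inequality for independent centered vectors in a Hilbert space \cite{Pi94}: for $p\ge2$,
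\begin{equation}\label{eq:ros}
\Bigl\|\sum\zeta_i\Bigr\|_{L^p}\le C_p\Bigl(\sum\bE|\zeta_i|^2\Bigr)^{1/2}+C_p\bigl\|\max|\zeta_i|\bigr\|_{L^p}.
\end{equation}
It extends to $1$-dependent vectors by separating even and odd indices.

\begin{lemma}\label{lem:qv}
If $I\subseteq[0,nL)$ is dyadic and $|I|\ge L$, then $\sum_{J\subseteq I}|\tV_J|^2\prec|I|$. The same holds for $\tU$.
\end{lemma}

\begin{proof}
Divide $I$ into runs $I'$ of $2m$ consecutive indices, the last possibly shorter. The vector $(\tV_J)_{J\subseteq I}$ is the sum over the runs of the vectors $(\tV_{J\cap I'})_{J\subseteq I}$, which are centered and $1$-dependent. There are $O(\log N)$ dyadic scales. So each of these vectors has norm $\prec m$, and second moment $\prec m$ by \eqref{eq:cov}. By \eqref{eq:ros}, their sum has norm $\prec|I|^{1/2}+m\le2|I|^{1/2}$. The argument for $\tU$ is identical.
\end{proof}

\section{Coupling of iterated sums}\label{sec:coupling}

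For $I=[k,l)$ and a Brownian motion $W$, put $t_I=|I|/N$ and
\[
W_I=W(l/N)-W(k/N),\qquad
W^{(2)}_I=\int_{k/N}^{l/N}\bigl(W(s)-W(k/N)\bigr)\otimes dW(s)+t_I\Gamma,
\]
with an It\^o integral. These satisfy the first relation in \eqref{eq:chen}. The aim of this section is the following result.

\begin{prop}\label{prop:coupling}
There is a Brownian motion $W$ with covariance $\Sigma$ such that, for all dyadic $I\subseteq[0,nL)$ with $|I|\ge L$,
\[
\xi_I-W_I\prec\delta,\qquad \xi^{(2)}_I-W^{(2)}_I\prec\delta\,t_I^{1/2}.
\]
\end{prop}

The summands will be revealed all at once and gradually, along an auxiliary time $u\in[0,2]$. In this time the coupling is adapted, so the difference of the iterated sums is a martingale.

\subsection{Conditioning on separators}

Let $Y_i=\tV_{[iL,(i+1)L)}$, and group the innovations into separators and interiors:
\[
\mathbf s_i=(\eta_k)_{iL-m\le k<iL+m},\qquad \mathbf r_i=(\eta_k)_{iL+m\le k<(i+1)L-m}.
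\]
Then $Y_i$ is a function of $(\mathbf s_i,\mathbf r_i,\mathbf s_{i+1})$. Put $P_i=\bE[Y_i\mid\mathbf s_i]$ and $P_i'=\bE[Y_{i-1}\mid\mathbf s_i]$. Since $L\ge4m$, no $\tV_k$ depends on two separators. Hence the conditional expectation of $Y_i$ given all separators is $P_i+P'_{i+1}$, and $P_i,P_i'\prec m$. Define
\[
Z_i'=L^{-1/2}(P_i+P_i'),\qquad Z_i''=L^{-1/2}(Y_i-P_i-P'_{i+1}),\qquad Z_i=Z_i'+Z_i''.
\]
The $Z'_i$ are independent and centered. Given the separators, so are the $Z''_i$. By Lemma~\ref{lem:qv}, $Z_i',Z_i''\prec1$. Moreover,
\begin{equation}\label{eq:cob}
Y_i=\sqrt L\,Z_i+P'_{i+1}-P_i'.
\end{equation}
The $Z_i$ are stationary and uncorrelated, so comparing asymptotic covariances in \eqref{eq:cob} gives $\bE[Z_i\otimes Z_i]=\tSigma$.

\subsection{Martingale embedding}

The next lemma is standard in filtering theory; compare \cite{EMZ}.

\begin{lemma}\label{lem:embed}
Let $Z\in\bR^M$ be bounded, with $\bE[Z\mid\cG]=0$. Let $B^\circ$ be an independent standard Brownian motion and $O(\lambda)=\lambda Z+B^\circ(\lambda)$. For $u\in[0,1)$, let $\cG_u$ be generated by $\cG$ and $O(\lambda)$, $\lambda\le u/(1-u)$. There is a standard $(\cG_u)$-Brownian motion $B$ such that
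\[
Z=\int_0^1\sigma(u)\,dB(u),\qquad \sigma(u)=\frac{\Cov(Z\mid\cG_u)}{1-u},
\]
and $\|\sigma(u)\|_{L^p}\le C_p(\|Z\|_{L^{2p}}^2+M)$.
\end{lemma}

\begin{proof}
Given $\cG$ and $O$ up to time $\lambda$, the law of $Z$ is proportional to
\[
e^{\langle O(\lambda),z\rangle-\lambda|z|^2/2}\,\bP(Z\in dz\mid\cG).
\]
Let $\bar Z_\lambda$ be its mean and $\Cov_\lambda$ its covariance. The process $\hat B_\lambda=O(\lambda)-\int_0^\lambda\bar Z_s\,ds$ is a Brownian motion in the filtration of the observations, and It\^o's formula gives $d\bar Z_\lambda=\Cov_\lambda d\hat B_\lambda$. Also $\bar Z_0=0$ and $\bar Z_\lambda\to Z$. Now substitute $\lambda=u/(1-u)$.

For the bound, note that $\tr\Cov(Z\mid\cG_u)\le\bE[|Z-c|^2\mid\cG_u]$ for every $\cG_u$-measurable $c$. Take $c=0$ if $u\le1/2$. Otherwise take $c=O(\lambda)/\lambda$, so that $Z-c$ is Gaussian with covariance $(1-u)u^{-1}\Id$.
\end{proof}

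We apply the lemma with independent noises $B^\circ$: first to all $Z_i'$ during $u\in[0,1]$, with $\cG$ trivial, and then to all $Z_i''$ during $u\in[1,2]$. In the second stage $\cG$ is generated by the separators and the noises of the first stage. In each stage the vectors are independent given $\cG$, so observing one of them gives no information on the others. In the joint filtration we thus obtain independent standard Brownian motions $B_i$ and martingales
\[
Z_i(u)=\int_0^u\sigma_i\,dB_i,\qquad Z_i(2)=Z_i .
\]
Put $A_i(u)=\sigma_i(u)^2$. For fixed $u$, this is a function of $\mathbf s_i,\mathbf r_i,\mathbf s_{i+1}$ and the two noises with index $i$. Hence
\begin{equation}\label{eq:A}
(A_i(u))_i\ \text{ is stationary and $1$-dependent},\qquad A_i(u)\prec1 .
\end{equation}
The deterministic matrix $\bar A(u)=\bE A_i(u)$ satisfies $\int_0^2\bar A(u)\,du=\tSigma$.

\subsection{Gaussian approximation}

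\begin{lemma}\label{lem:gauss}
There are independent centered Gaussian vectors $G_0,\dots,G_{n-1}$ with covariance $\tSigma$ such that, for all dyadic $J\subseteq[0,n)$,
\[
Z_J-G_J\prec1,\qquad Z_J^{(2)}-G_J^{(2)}\prec|J|^{1/2}.
\]
\end{lemma}

\begin{proof}
We use the unnormalized Haar functions $e_I=1_{I_-}-1_{I_+}$, for dyadic $I\subseteq[0,n)$ with $|I|\ge2$. We add an index $*$ with $e_*=1$ and $|*|=n$, regarded as strictly containing every interval. The Haar transform $\hat z_I=\sum_ie_I(i)z_i$ is an invertible map of $(\bR^M)^n$. By Parseval's identity, for each scale $2^j$,
\begin{equation}\label{eq:parseval}
\sum_{|I|=2^j}|z_I|^2\le\sum_I|\hat z_I|^2 .
\end{equation}

The martingale $\hat Z(u)$ has covariance rate $\cC(u)$, with $M\times M$ blocks
\[
\cC_{IJ}=\sum_ie_I(i)e_J(i)A_i.
\]
Its mean $\bar\cC$ is block diagonal, with blocks $|I|\bar A$. The blocks of $E=\cC-\bar\cC$ vanish unless $I$ and $J$ are nested. Let $E^\triangle$ have blocks $E_{IJ}$ for $I\subsetneq J$, $\frac12E_{II}$ on the diagonal, and $0$ elsewhere. Define
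\[
Q=(\Id+\bar\cC)^{1/2},\qquad H=E^\triangle Q^{-1}.
\]
Then $HQ+QH^T=E$, and so
\begin{equation}\label{eq:factor}
(Q+H)(Q+H)^T=\cC+HH^T+\Id .
\end{equation}
In particular, $Q+H$ is invertible.

We claim that, uniformly in $u$,
\begin{equation}\label{eq:H}
\|H(u)\|_{\op}\prec1 .
\end{equation}
Fix $u$ and use an orthonormal eigenbasis of $\bar A(u)$ in $\bR^M$. Let $z$ be a basis vector with eigenvalue $\lambda$. The column of $E^\triangle$ indexed by $(J,z)$ equals
\[
\sum_{i\in J}\mathbf e_i\otimes(A_i-\bar A)z,
\]
where $\mathbf e_i$ is a deterministic vector with $O(\log N)$ nonzero entries, each at most $1$ in modulus. We have $|A_iz|^2\le\|A_i\|_{\op}\langle z,A_iz\rangle$. Distinguishing whether $\|A_i\|_{\op}\le N^\eps$ or not, we get $\bE|A_iz|^2\prec\lambda+N^{-1}$. By \eqref{eq:A} and \eqref{eq:ros}, the column has norm $\prec(1+|J|\lambda)^{1/2}$. To pass to $H$ we divide this column by exactly $(1+|J|\lambda)^{1/2}$, so all columns of $H$ have norm $\prec1$. Columns with the same $z$ and with $J$ at the same scale have disjoint supports. The columns therefore form $O(M\log N)$ orthogonal families, which proves \eqref{eq:H}.

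Add to the filtration two standard Brownian motions $B',B''$ in $(\bR^M)^n$, independent of each other and of everything else. Define
\[
dB^*=(Q+H)^{-1}\bigl(d\hat Z+H\,dB'+dB''\bigr),\qquad d\hat G=\bar\cC^{1/2}dB^*,
\]
both starting from zero. By \eqref{eq:factor} and L\'evy's characterization, $B^*$ is a standard Brownian motion. Since $\bar\cC$ is deterministic, the inverse Haar transform of $\hat G$ consists of independent Gaussian martingales $G_i(u)$ with covariance rate $\bar A(u)$. The vectors $G_i=G_i(2)$ have the required law.

The difference $D=Z-G$ satisfies
\[
d\hat D=(Q-\bar\cC^{1/2}+H)\,dB^*-H\,dB'-dB'',
\]
and $\|Q-\bar\cC^{1/2}\|_{\op}\le1$. Together with \eqref{eq:parseval}, this shows that for any adapted vectors $c_I$ and any scale $2^j$,
\begin{equation}\label{eq:bracket}
\frac{d}{du}\Bigl\langle\sum_{|I|=2^j}\int c_I\cdot dD_I\Bigr\rangle\le C(1+\|H\|_{\op})^2\sum_{|I|=2^j}|c_I|^2 .
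\end{equation}
By \eqref{eq:H} and the Burkholder--Davis--Gundy inequality, $D_I(u)\prec1$ for every dyadic $I$ and every $u$. This includes the first assertion.

For the second, by \eqref{eq:chen} it suffices to bound, for each scale $2^j\ge2$,
\[
\mathcal M(u)=\sum_{I\subseteq J,\ |I|=2^j}\bigl(Z_{I_-}\otimes Z_{I_+}-G_{I_-}\otimes G_{I_+}\bigr)(u).
\]
The martingales $Z_{I_-}$ and $Z_{I_+}$ have zero covariation, as do $G_{I_-}$ and $G_{I_+}$. So It\^o's formula has no correction term:
\[
d\mathcal M=\sum_I\bigl(D_{I_-}\otimes dZ_{I_+}+dZ_{I_-}\otimes D_{I_+}\bigr)
+\sum_I\bigl(G_{I_-}\otimes dD_{I_+}+dD_{I_-}\otimes G_{I_+}\bigr).
\]
The quadratic variation of the first sum grows at rate
\[
\sum_I\bigl(|D_{I_-}|^2\tr A_{I_+}+|D_{I_+}|^2\tr A_{I_-}\bigr)\prec|J|.
\]
For the second sum, apply \eqref{eq:bracket} to each entry. Since $G_{I_\pm}(u)\prec|I|^{1/2}$, its rate is also $\prec|J|$. Hence $\mathcal M(2)\prec|J|^{1/2}$.
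\end{proof}

\subsection{Proof of Proposition~\ref{prop:coupling}}

Choose a standard Brownian motion $B$ in $\bR^M$ such that the increment of $\widetilde W=\tSigma^{1/2}B$ over $[iL/N,(i+1)L/N]$ is $\sqrt{L/N}\,G_i$ for each $i$. Put $W=\Sigma^{1/2}B$.

Write $I=[jL,j'L)$ and $J=[j,j')$. We shall use that $\sqrt{L/N}\asymp\delta$ and $(L/N)|J|^{1/2}\asymp\delta t_I^{1/2}$.

By \eqref{eq:cov} and \eqref{eq:sqrt}, $\tSigma^{1/2}-\Sigma^{1/2}\prec\delta$. So replacing $W$ by $\widetilde W$ changes $W_I$ by $O_\prec(\delta t_I^{1/2})$ and its iterated integral by $O_\prec(\delta t_I)$. The iterated integral of $\widetilde W$ equals $(L/N)G_J^{(2)}$ plus the iterated integrals over the $|J|$ individual blocks. These are independent, centered and $\prec L/N$. Thus
\begin{equation}\label{eq:Wside}
W_I=\sqrt{L/N}\,G_J+O_\prec(\delta),\qquad W_I^{(2)}=(L/N)G^{(2)}_J+t_I\Gamma+O_\prec(\delta t_I^{1/2}).
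\end{equation}

On the dynamical side, $\tV^{(2)}_I=Y^{(2)}_J+\sum_{i\in J}\tV^{(2)}_{[iL,(i+1)L)}$. Insert \eqref{eq:cob} and sum by parts:
\begin{equation}\label{eq:parts}
\tV^{(2)}_I=LZ^{(2)}_J+\sum_{i\in J}\Psi_i+\sqrt L\,Z_J\otimes P'_{j'}-P'_j\otimes Y_J,
\end{equation}
where
\[
\Psi_i=\tV^{(2)}_{[iL,(i+1)L)}+P_i'\otimes Y_i-\sqrt L\,Z_i\otimes P'_{i+1}.
\]
The sequence $(\Psi_i)$ is stationary and $1$-dependent. By \eqref{eq:chen} and Lemma~\ref{lem:qv}, $\Psi_i\prec L$. The identity \eqref{eq:parts} holds for every interval $J$, and $\bE Z^{(2)}_J=0$. Taking expectations and letting $|J|\to\infty$ with $N$ fixed, we find $\bE\Psi_i=L\tGamma$. By \eqref{eq:ros},
\[
\sum_{i\in J}\Psi_i=|I|\tGamma+O_\prec(L|J|^{1/2}).
\]
The last two terms of \eqref{eq:parts} are $\prec L|J|^{1/2}$ by Lemma~\ref{lem:qv} and \eqref{eq:cob}.

Finally, by Lemma~\ref{lem:qv}, \eqref{eq:chen} and the Cauchy--Schwarz inequality, the terms containing $\tU$ contribute $O_\prec(N^{-1/2})$ to $\xi_I$ and $O_\prec(N^{-1/2}t_I)$ to $\xi_I^{(2)}$. Using \eqref{eq:cob} and \eqref{eq:cov}, we conclude that
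\[
\xi_I=\sqrt{L/N}\,Z_J+O_\prec(\delta),\qquad \xi_I^{(2)}=(L/N)Z^{(2)}_J+t_I\Gamma+O_\prec(\delta t_I^{1/2}).
\]
Compare this with \eqref{eq:Wside} and apply Lemma~\ref{lem:gauss}. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Outline}

We compare the recursion \eqref{eq:rec} path by path with the flow \eqref{eq:flow}, driven by the Brownian motion of Proposition~\ref{prop:coupling}. Measuring the two drivers in a H\"older rough path metric with exponent above $1/3$ would lose a power of $\delta$. We work instead at the critical scaling of Proposition~\ref{prop:coupling}, where each dyadic scale contributes an error of order $\delta$ and there are only $O(\log N)$ scales. The argument follows Davie's discrete method \cite{Da08} and the approximate flows of Bailleul \cite{Ba15}. A related loss is avoided for Gaussian rough paths in \cite{FR14}.

For $I=[k,l)$, put $\phi_I=\phi_{k/N,l/N}$ and
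\begin{align*}
\Theta_I(x)&=x+t_Ia_0(x)+h(x)\xi_I+h^{(2)}(x)\xi_I^{(2)},\\
\Theta^W_I(x)&=x+t_Ia_0(x)+h(x)W_I+h^{(2)}(x)W_I^{(2)}.
\end{align*}

\begin{lemma}\label{lem:flow}
For every interval $I\subseteq[0,nL)$, we have $\|\phi_I-\Theta_I^W\|_{C^2(\bR^d)}\prec t_I^{3/2}$.
\end{lemma}

\begin{proof}
Let $s=k/N$, $t=l/N$ and $W_{s,u}=W(u)-W(s)$. By \eqref{eq:unif} and the standard moment bounds for stochastic flows \cite[Ch.~4]{Ku90}, the function $\phi_{s,u}(x)-x$ and its first three derivatives are $\prec(u-s)^{1/2}$ at each $x$. Inserting this in \eqref{eq:flow}, we see that $\phi_{s,u}(x)-x-h(x)W_{s,u}$ and its first three derivatives are $\prec u-s$. Now
\begin{multline*}
\phi_I(x)-\Theta^W_I(x)=\int_s^t\bigl(a_N(\phi_{s,u}(x))-a_N(x)\bigr)\,du\\
+\int_s^t\bigl(h(\phi_{s,u}(x))-h(x)-Dh(x)[h(x)W_{s,u}]\bigr)\,dW(u).
\end{multline*}
By Taylor's formula, the two integrands and their first three derivatives are $\prec(u-s)^{1/2}$ and $\prec u-s$ respectively. So the left side and its first three derivatives are $\prec t_I^{3/2}$ at each $x$. They vanish outside $[-2R,2R]^d$. Apply the Sobolev embedding $W^{3,p}\subset C^2$, $p>d$, on each of the $O(R^d)$ unit cubes covering this set.
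\end{proof}

\subsection{The proof}

For dyadic $I\subseteq[0,nL)$, put
\[
\omega(I)=t_I+\sum_{J\subseteq I}|\xi_J|^2,\qquad \cV(I)=\sum_{k\in I}|\rho_k| .
\]
Then $\omega(I_-)+\omega(I_+)\le\omega(I)$ and $|\xi_I|^2\le\omega(I)$. Also $|\xi^{(2)}_I|\le\omega(I)$ by \eqref{eq:chen}. Lemma~\ref{lem:qv} gives
\begin{equation}\label{eq:omega}
\omega(I)\prec t_I\qquad\text{if }|I|\ge L .
\end{equation}
We shall also use the standard bounds
\begin{equation}\label{eq:BM}
W_I\prec t_I^{1/2},\qquad W^{(2)}_I\prec t_I,\qquad \sup_{|t-s|\le L/N}|\phi_{0,t}(x_0)-\phi_{0,s}(x_0)|\prec\delta,
\end{equation}
valid for all intervals $I\subseteq[0,nL)$, with $s,t\in[0,nL/N]$.

Fix $0<\eps<(1-2\kappa)/9$ and let $K=N^\eps$. For large $N$, both $M$ and $\log N$ are at most $K$. There is an event of probability $1-O(N^{-1})$ on which the conclusion of Lemma~\ref{lem:limit} holds, and on which all the bounds in Proposition~\ref{prop:coupling}, Lemma~\ref{lem:flow}, \eqref{eq:omega} and \eqref{eq:BM} hold as inequalities with a factor $K$. In Steps 1--4 we argue deterministically on this event. We write $A\lesssim B$ or $A=O_K(B)$ if $|A|\le CK^cB$, where $c$ is an absolute constant. In particular, for every interval $I$,
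\begin{equation}\label{eq:lip}
|D\phi_I|+|D^2\phi_I|\lesssim1 .
\end{equation}

Call a dyadic interval \emph{short} if $t_I\le K^{-8}$. Intervals of length $L$ are short, by the choice of $\eps$. Every short interval satisfies $\omega(I)\le K^{-7}$.

\medskip
\noindent\textit{Step 1.} We show that for short $I=[k,l)$,
\begin{equation}\label{eq:step1}
r_I:=|\bar x_l-\Theta_I(\bar x_k)|\lesssim\omega(I)^{3/2}+\cV(I).
\end{equation}
If $|I|=1$, then $r_I=|\rho_k|$ by \eqref{eq:rec}. Otherwise Taylor's formula and Chen's relation give
\[
\Theta_{I_+}\circ\Theta_{I_-}-\Theta_I=O_K(\omega(I)^{3/2}).
\]
Moreover, $\Lip\Theta_{I_+}\le1+CK^2\omega(I)^{1/2}\le1+1/\log N$. Hence
\[
r_I\le(1+1/\log N)\,r_{I_-}+r_{I_+}+O_K(\omega(I)^{3/2}).
\]
Iterate this over the $O(\log N)$ scales. The product of the factors is bounded. At each scale, $\sum\omega(J)^{3/2}\le\omega(I)^{3/2}$ by superadditivity. This proves \eqref{eq:step1}.

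\medskip
\noindent\textit{Step 2.} For dyadic $I$ with $|I|\ge L$, define a corrected flow by
\[
F_I=\phi_I+\Xi_I,\qquad \Xi_I=\Theta_I-\Theta_I^W=h\,(\xi_I-W_I)+h^{(2)}\,(\xi^{(2)}_I-W_I^{(2)}).
\]
Proposition~\ref{prop:coupling} and Lemma~\ref{lem:flow} give
\begin{equation}\label{eq:F}
\|\Xi_I\|_{C^2}\lesssim\delta,\qquad F_I-\Theta_I=O_K(t_I^{3/2}).
\end{equation}
We show that if $|I|\ge2L$, then
\begin{equation}\label{eq:step2}
F_{I_+}\circ F_{I_-}-F_I=O_K(\delta t_I).
\end{equation}

Write $t=t_I$, so that $\delta\le t^{1/2}$, and $d_\pm=\xi_{I_\pm}-W_{I_\pm}$. Fix $x$, and put $x'=\phi_{I_-}(x)$ and $z=\Xi_{I_-}(x)$. Then
\[
x'=x+O_K(t^{1/2}),\qquad z=h(x)d_-+O_K(\delta t^{1/2}),\qquad x'+z=x+h(x)\xi_{I_-}+O_K(t).
\]
By Lemma~\ref{lem:flow}, $D\phi_{I_+}=\Id+D(hW_{I_+})+O_K(t)$ and $D^2\phi_{I_+}=O_K(t^{1/2})$. Therefore
\[
\phi_{I_+}(x'+z)=\phi_I(x)+\Xi_{I_-}(x)+h^{(2)}(x)(d_-\otimes W_{I_+})+O_K(\delta t).
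\]
Since $d_+=O_K(\delta)$ and $\xi^{(2)}_{I_+}-W^{(2)}_{I_+}=O_K(\delta t^{1/2})$, we also have
\[
\Xi_{I_+}(x'+z)=\Xi_{I_+}(x)+h^{(2)}(x)(\xi_{I_-}\otimes d_+)+O_K(\delta t).
\]
Add these two identities and observe that
\[
d_-\otimes W_{I_+}+\xi_{I_-}\otimes d_+=\xi_{I_-}\otimes\xi_{I_+}-W_{I_-}\otimes W_{I_+}.
\]
By Chen's relation the sum is $\phi_I(x)+\Xi_I(x)+O_K(\delta t)$, which is \eqref{eq:step2}.

\medskip
\noindent\textit{Step 3.} We show that for short $I^0=[k_0,l_0)$ with $|I^0|\ge L$,
\begin{equation}\label{eq:step3}
\bar x_{l_0}-\phi_{I^0}(\bar x_{k_0})=O_K(\delta+\cV).
\end{equation}
Let $\psi_k=\phi_{k/N,l_0/N}$. For dyadic $I=[k,l)\subseteq I^0$ with $|I|\ge L$, put
\[
\mathcal E_I=\psi_l(F_I(\bar x_k))-\psi_k(\bar x_k).
\]
By \eqref{eq:step1}, \eqref{eq:F} and \eqref{eq:omega},
\begin{equation}\label{eq:local}
\bar x_l-F_I(\bar x_k)=O_K\bigl(t_I^{3/2}+\cV(I)\bigr).
\end{equation}
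If $|I|=L$, then $t_I^{1/2}\asymp\delta$, and so $\mathcal E_I=\psi_l(\bar x_l)-\psi_k(\bar x_k)+O_K(\delta t_I+\cV(I))$. Summing, we get
\begin{equation}\label{eq:bottom}
\sum_{I\subseteq I^0,\ |I|=L}\mathcal E_I=\bar x_{l_0}-\phi_{I^0}(\bar x_{k_0})+O_K(\delta+\cV).
\end{equation}

Suppose now that $|I|\ge2L$, and let $k'$ be the midpoint of $I$. Define
\[
\Delta=\psi_l\circ F_{I_+}-\psi_{k'}=\psi_l\circ(\phi_{I_+}+\Xi_{I_+})-\psi_l\circ\phi_{I_+}.
\]
By \eqref{eq:lip} and \eqref{eq:F}, $\Lip\Delta\lesssim\delta$. We have the identity
\[
\mathcal E_I-\mathcal E_{I_-}-\mathcal E_{I_+}
=\bigl[\psi_l(F_I(\bar x_k))-\psi_l(F_{I_+}(F_{I_-}(\bar x_k)))\bigr]+\bigl[\Delta(F_{I_-}(\bar x_k))-\Delta(\bar x_{k'})\bigr].
\]
By \eqref{eq:step2} and \eqref{eq:local}, this is $O_K(\delta t_I+\delta\cV(I))$. Summed over all $I$ and all $O(\log N)$ scales, these errors amount to $O_K(\delta+\cV)$. So the sum in \eqref{eq:bottom} equals $\mathcal E_{I^0}+O_K(\delta+\cV)$. As $\mathcal E_{I^0}=\Xi_{I^0}(\bar x_{k_0})=O_K(\delta)$, we obtain \eqref{eq:step3}.

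\medskip
\noindent\textit{Step 4.} Let $l\le nL$ be a multiple of $L$. Then $[0,l)$ is a disjoint union of $O(K^8+\log N)$ short dyadic intervals of length at least $L$. Telescoping $\phi_{k/N,l/N}(\bar x_k)$ along them and using \eqref{eq:lip} and \eqref{eq:step3}, we get
\[
\bar x_l-\phi_{0,l/N}(x_0)=O_K(\delta+\cV).
\]
Any other index is reached from a multiple of $L$ through $O(\log N)$ dyadic intervals inside one block. By \eqref{eq:step1}, $\bar x$ moves by $O_K(\delta+\cV)$ across each of them. With \eqref{eq:BM}, it follows that the linear interpolation of $\bar x$ is uniformly within $O_K(\delta+\cV)$ of $\phi_{0,\cdot}(x_0)$.

If this bound is less than $1$, then by Lemma~\ref{lem:limit} the sequence $\bar x_k$, $k\le N$, stays in $[-R,R]^d$ and so equals $x_k$. In all cases, therefore, with probability $1-O(N^{-1})$,
\begin{equation}\label{eq:final}
\min\{1,\|X_N-X\|_\infty\}\le CN^{c\eps}(\delta+\cV).
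\end{equation}

\medskip
\noindent\textit{Step 5.} Take $\kappa=1/\beta$. Then $\delta\asymp N^{-1/2+1/\beta}$, and $\bE\cV\prec\delta$ by \eqref{eq:V}. Taking expectations in \eqref{eq:final} gives the bound on $\cW$, since $\eps$ is arbitrarily small.

Next take $\kappa=3/(2\beta+2)$. By \eqref{eq:V} and Markov's inequality,
\[
\bP(\cV>\delta)\prec Nm^{-\beta}\asymp\delta\asymp N^{-\frac{\beta-2}{2\beta+2}}=N^{-\frac{1-2\gamma}{2+2\gamma}} .
\]
Together with \eqref{eq:final}, this gives the bound on $\Pi$. \qed

\section{Nonuniformly expanding maps}\label{sec:NUE}

\subsection{Rates of homogenization}

We recall the setting of \cite[Section~5.1]{CDKM}. The map $f$ acts measurably on a complete, separable, bounded metric space. A closed subset $Y$ carries a probability measure $\nu$ and an at most countable partition, modulo null sets, into sets of positive measure. An integrable return time $\tau\ge1$ is constant on each element, and $F=f^\tau$ maps each element bijectively and nonsingularly onto $Y$, modulo null sets. For $y,y'$ in the same element one requires
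\begin{gather*}
d(Fy,Fy')\ge\lambda\,d(y,y'),\qquad d(f^ky,f^ky')\le C\,d(Fy,Fy')\quad(0\le k\le\tau(y)),\\
|\log\mathcal J(y)-\log\mathcal J(y')|\le C\,d(Fy,Fy')^{\theta},
\end{gather*}
where $\lambda>1$, $\theta\in(0,1]$ and $\mathcal J$ is the Jacobian of $F$ with respect to $\nu$. Finally, each cylinder of $F$ has the same measure as its closure. Let $\mu$ be the $f$-invariant probability measure obtained from the absolutely continuous invariant measure of $F$.

\begin{thm}\label{thm:NUE}
Suppose that the values of $\tau$ have greatest common divisor $1$, and that $\nu(\tau\ge j)=O(j^{-\beta})$ with $\beta>2$. Under \eqref{eq:hyp}, for every $\eps>0$,
\[
\cW(X_N,X)=O\bigl(N^{-\frac12+\frac1\beta+\eps}\bigr),\qquad
\Pi(X_N,X)=O\bigl(N^{-\frac{\beta-2}{2\beta+2}+\eps}\bigr).
\]
If $\tau$ has finite moments of all orders, both distances are $O(N^{-1/2+\eps})$.
\end{thm}

\begin{proof}
The Markov chain is constructed for these maps in \cite[Section~5.2]{CDKM}, with $\pi$ defined almost everywhere. It is aperiodic by the assumption on $\tau$, and (M1)--(M3) hold. Hence so does Proposition~\ref{prop:approx}, and the rest of the proof of Theorem~\ref{thm:main} used nothing else about $f$. For the last statement, take $\beta$ large.
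\end{proof}

\begin{rmk}
The proof applies equally to any stationary sequence $(y_k)$ which is jointly stationary with an iid sequence and satisfies the estimate of Proposition~\ref{prop:approx}. This includes iid fast variables.
\end{rmk}

\subsection{Optimality of the rates}

As for Birkhoff sums in \cite{CDKM}, the obstruction is a single long laminar phase.

\begin{proof}[Proof of Proposition~\ref{prop:opt}]
Take $d=1$, $a=0$ and $b(x,y)=v(y)$, where $v$ is Lipschitz, centered, and equal to $1$ on $[0,1/2]$. Then $X$ is a Brownian motion with constant variance. Let $N^\gamma\le m\le N^{1/2}$ be an integer. We claim that, in every coupling and for large $N$,
\begin{equation}\label{eq:lower}
\bP\bigl(\|X_N-X\|_\infty\ge m/(4\sqrt N)\bigr)\ge cNm^{-\beta}.
\end{equation}

After an initial incomplete word, the chain of Subsection~\ref{sec:MC} runs through iid words $w_1,w_2,\dots$, whose heights have a finite mean $\bar h$. When a word starts, the orbit is in $(1/2,1]$, and its return time is determined by the first letter of the word. By \cite[Prop.~2.2]{CDKM}, this return time has the law of $\tau$ under normalized Lebesgue measure. Call the word \emph{long} if this return time exceeds $m$. By \eqref{eq:tails}, a word is long with probability $p\asymp m^{-\beta}$.

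Let $j=[c_1N]$, with $c_1$ so small that $jp\le1/2$ and $j\bar h\le N/16$. For $i\le j$, let $E_i$ be the event that $w_i$ is the first long word and starts by time $N/2$. By Markov's inequality, $w_i$ starts after time $N/2$ with probability at most $1/4+o(1)$. The word $w_i$ is independent of its predecessors and of its starting time, so
\[
\bP(E_i)\ge p\bigl(1-jp-\tfrac14-o(1)\bigr)\ge p/8.
\]
These events are disjoint, and their union has probability at least $jp/8\asymp Nm^{-\beta}$.

On this union the orbit spends $m$ consecutive steps in $[0,1/2]$ before time $N$. So $X_N$ increases by $m/\sqrt N$ over some interval $[k/N,(k+m)/N]\subset[0,1]$. The probability that $X$ moves by more than $m/(2\sqrt N)$ over any such interval is at most $CNe^{-cm}$, which is negligible. This proves \eqref{eq:lower}.

The choice $m=\lceil N^\gamma\rceil$ gives the lower bound on $\cW$. The choice $m=\lceil N^{3/(2\beta+2)}\rceil$ gives the lower bound on $\Pi$.
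\end{proof}

\end{document}
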